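\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Collapsing the volume of closed manifolds under an upper sectional curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed connected smooth manifold of dimension $n\geq 3$. We prove that $M$ carries metrics with sectional curvature $K<1$, diameter at most $D(n)$ and arbitrarily small volume. No topological hypothesis is made. In particular, characteristic numbers bound the volume from below when $|K|\leq 1$, but give no bound when only $K\leq 1$ is assumed. The main tools are logarithmic barriers on thin collars and thin annuli, similar to those of Duncan and Nguyen for the $\sigma_k$-Loewner-Nirenberg problem.
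\end{abstract}

\tableofcontents

\section{Introduction}

A basic question in Riemannian geometry is how much volume a curvature bound forces a closed manifold $M^n$ to have. For the two-sided bound $|K_g|\leq 1$ on the sectional curvature, this is the minimal volume problem of Gromov \cite{Gro82}. The infimum of the volume is then positive if the Euler characteristic or a Pontryagin number of $M$ is non-zero, by Chern-Weil theory. It is also positive if $M$ has non-zero simplicial volume \cite{Gro82}, and here a lower curvature bound is enough. It vanishes if $M$ has a polarised $F$-structure, by the work of Cheeger \& Gromov \cite{CG86}.

In this paper we keep only the upper bound, and ask whether
\begin{equation}\label{inf}
\inf\{\vol(M,g):K_g\leq 1\}
\end{equation}
can be positive. It is positive for $S^2$ and $\mathbb{RP}^2$, by the Gauss-Bonnet theorem. In every even dimension, Klingenberg's injectivity radius estimate \cite{Kli59} bounds the volume from below among metrics with $0<K_g\leq1$. On the other hand, Gromov \cite[1.6]{Gro78} found that $S^3$ has metrics with $K_g\leq 1$ and arbitrarily small diameter. Buser \& Gromoll \cite{BG88} gave the details, and Bavard \cite{Bav87} extended the result to closed three-manifolds. Fukaya \& Yamaguchi \cite{FY91} showed that such examples disappear when a lower curvature bound is imposed as well.

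The infimum \eqref{inf} vanishes for non-positively curved manifolds, by scaling, and for manifolds of zero minimal volume. It also vanishes for manifolds obtained by filling the torus cusps of a hyperbolic manifold with copies of $T^{n-2}\times D^2$ (see Section \ref{s:tube}). These include the closed orientable three-manifolds and, by a theorem of Ivan\v{s}i\'c \cite{Iv04,Iv12}, the sphere $S^4$. As far as we know, the general question has remained open for $n\geq 4$, already for $\mathbb{CP}^2$. Our main result answers it in all dimensions.

\begin{thm}\label{A}
For each $n\geq 3$ there is a constant $D(n)$ with the following property. For every closed connected smooth $n$-manifold $M$ and every $\ep>0$, there exists a smooth metric $g$ on $M$ with
\[
K_g<1,\qquad \diam(M,g)\leq D(n),\qquad \vol(M,g)<\ep .
\]
\end{thm}

\begin{rmk}
Thus $S^2$ and $\mathbb{RP}^2$ are the only closed connected manifolds for which \eqref{inf} is positive. After rescaling, every closed manifold of dimension $n\geq3$ has metrics of unit volume with $K_g<\ep$. This applies for instance to $\mathbb{CP}^m$ ($m\geq2$), $\mathbb{HP}^m$, the $K3$ surface and all exotic spheres.
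\end{rmk}

\begin{rmk}
We do not prove that the diameter can be made small together with the volume. The curvature of our metrics is unbounded below as $\ep\to0$, which cannot be avoided in general by the results recalled above.
\end{rmk}

To describe the proof we need two definitions. Let $(W,g)$ be compact. At $x\in\partial W$, let $K^{\max}(x)$ be the largest sectional curvature, and let $\kappa_-(x)\geq 0$ be the negative part of the smallest principal curvature of $\partial W$. We call $(W,g)$ \emph{tame} if
\[
K_g<1\ \text{ on }W\qquad\text{and}\qquad K^{\max}+\kappa_-^2<1\ \text{ on }\partial W .
\]
Given a closed Riemannian manifold $(N,h)$ and $a,\Lambda>0$, the \emph{$(h,a,\Lambda)$-cusp} is the metric $dr^2+a^2e^{2\Lambda r}h$ on $N\times\R$, considered near $r=0$. We cut $M$ along an embedded torus $T^{n-1}$ and treat separately the two sides and a slab around the torus.

\begin{thm}\label{B}
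Every compact connected $n$-manifold with non-empty boundary has tame metrics of diameter at most $24n$ and arbitrarily small volume.
\end{thm}

\begin{thm}\label{C}
Let $n\geq 3$, let $h$ be the standard metric on $T^{n-1}=\R^{n-1}/\Z^{n-1}$, and let $a,\ep>0$. For arbitrarily large $\Lambda$, there is a metric on $T^{n-1}\times[-1,1]$ with $K<1$ and volume less than $\ep$, which agrees near each boundary component with the side $r\geq0$ of the $(h,a,\Lambda)$-cusp. Every point is within a distance $D'(n)$ of each boundary component.
\end{thm}

The proof of Theorem \ref{B} adapts an idea of Duncan \& Nguyen \cite{DN23}. In their solution of the $\sigma_k$-Loewner-Nirenberg problem, they dispense with any curvature hypothesis on the background metric by using barriers of the form
\[
c\,\ln\frac{r_+-r}{r_+-r_-}+m
\]
on thin annuli $\{r_-<r<r_+\}$. Such a barrier takes a prescribed value $m$ on the inner sphere and tends to $-\infty$ at the outer sphere. It is a subsolution because its steep gradient outweighs the background geometry, and finitely many such annuli are used to cover a neighbourhood of the boundary. We use no theorem of \cite{DN23}, but we use the steep-gradient idea in the first construction below, and the barriers in the second resemble theirs in form.
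\begin{enumerate}
\item If $g=v^{-2}\bar g$, then for every $2$-plane $\Pi$,
\begin{equation}\label{conf}
K_g(\Pi)=v^2K_{\bar g}(\Pi)+v\operatorname{tr}_\Pi\nabla^2_{\bar g}v-|\nabla_{\bar g}v|_{\bar g}^2 .
\end{equation}
On a thin collar, a logarithmic conformal factor makes the last term dominant. This turns any tame boundary into any prescribed cusp at almost no cost in volume, and Theorem \ref{B} follows one handle at a time.
\item For Theorem \ref{C}, we write the slab as $\Sigma\times S^1$, cover the part of $\Sigma$ that has large volume by finitely many balls, and shrink the circle over one ball at a time. Each shrinking creates positive curvature near a sphere, which we remove by surgery along codimension two submanifolds. The difficulty is that the spheres cross. We overcome it by placing around each ball a barrier on a thin annulus. The barrier is high enough to hide all earlier operations, and the annulus is so thin that it adds almost no volume.
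\end{enumerate}

Several other ingredients have antecedents. Surgery in thin tubes around closed geodesics, using very short circles, underlies the three-dimensional constructions of \cite{Gro78,BG88,Bav87}. Building a metric along a handle decomposition follows Gromov \& Lawson \cite{GL80}. The rapid oscillation in Section \ref{s:remove} is in the spirit of Nash \cite{Nas54} and Lohkamp \cite{Loh94}. The logarithmic cut-off used there is the one behind the local flexibility theorem of B\"ar \& Hanke \cite{BH22}. Exponentiating a Morse function whose critical points have been moved aside is a device used in conformal geometry by Yuan \cite{Yua23}.

Theorem \ref{B} is proved in Section \ref{sB}, Theorem \ref{C} in Section \ref{sC}, and Theorem \ref{A} in Section \ref{sA}. An auxiliary function is constructed in the appendix.\medskip

\noindent\textbf{Notation:} Principal curvatures are taken with respect to the outward normal $\nu$, and are positive for a Euclidean ball. Under $g=v^{-2}\bar g$ they transform by
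\begin{equation}\label{princ}
\kappa=v\bar\kappa-\partial_{\bar\nu}v .
\end{equation}
The sectional curvatures of $dr^2+f(r)^2h$ are convex combinations of $-f''/f$ and $(K_h-f'^2)/f^2$. The condition $K<1$ is vacuous in dimension one and is preserved by Riemannian products. We write $S^1_\delta$ for the circle with metric $\delta^2d\theta^2$.

\section{Proof of Theorem \ref{B}: manifolds with boundary}\label{sB}

\subsection{Collars}

\begin{prop}\label{collar}
Let $(W,g)$ be tame, let $h$ be any metric on $N=\partial W$, and let $\ep>0$. There is an $a_0$ such that the following holds for every $a\geq a_0$ and every $\Lambda$ sufficiently large depending on $a$. The metric $g$ extends with $K<1$ over an exterior collar $N\times[0,1]$, and near the new boundary it is the side $r\leq0$ of the $(h,a,\Lambda)$-cusp. The collar has volume less than $\ep$, and the segments $\{x\}\times[0,1]$ have length less than $\ep$.
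\end{prop}

\begin{proof}
Extend $g$ smoothly as $dt^2+g_t$ on $N\times[0,\delta_0]$. Take $\delta_0<1$ so small that $K^{\max}+\kappa_-^2<1$ on every level set of $t$. Let $\delta\leq\delta_0$ and put $s=\delta-t$.\medskip

\noindent\textbf{Step 1:} Let $v(t)$ be concave, equal to $1$ for $t\leq\delta/4$ and to $2s/\delta$ for $s\leq\delta/4$. Then $\nabla^2v\leq|v'|\kappa_-g$. By \eqref{conf}, the metric $v^{-2}g$ satisfies
\[
K\leq v^2K^{\max}+2v|v'|\kappa_--v'^2\leq v^2(K^{\max}+\kappa_-^2)<1 .
\]

\noindent\textbf{Step 2:} Fix a cut-off $\chi_0$ which is $0$ on $(-\infty,-1]$ and $1$ near $[0,\infty)$. For $T\geq1$ put $\chi=\chi_0(T^{-1}\ln(4s/\delta))$. On $\{s\leq\delta/4\}$, replace $g$ by
\[
\bar g=ds^2+\chi g_{\delta-s}+(1-\chi)h .
\]
Since $|s\chi'|+|s^2\chi''|\leq C/T$, we have $s|\nabla_{\bar g}^2s|+s^2|K_{\bar g}|\leq C(s+T^{-1})$, with $C$ independent of $\delta$ and $T$. So on this region the curvature of $v^{-2}\bar g$ is at most
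\[
4\delta^{-2}\big(-1+C(\delta+T^{-1})\big).
\]
Fix $T$ large, so that this is negative for small $\delta$, and stop at $s=e^{-T}\delta/8$. With $T$ fixed, the length and volume of the collar so far are $O(\delta)$. Near its end the metric is $dr^2+f^2h$ with $f=1/v$ and $f'=1/s$, and the final value of $f$ is $4e^T$. Fix $\delta$ so small that the length and volume are less than $\ep/2$, and $f'^2>\max K_h$ at the end.\medskip

\noindent\textbf{Step 3:} Let $a\geq a_0:=8e^T$. For large $\Lambda$, the number $\Lambda(a-4e^T)$ lies strictly between the final value of $f'$ and $\Lambda a$. Hence $f$ extends as a smooth convex function over an interval of length $1/\Lambda$, ending with the germ of $ae^{\Lambda r}$ at $r=0$ after a shift of $r$. This piece has $K\leq0$ and volume at most $a^{n-1}\vol(N,h)/\Lambda$.
\end{proof}

\subsection{Joining two cusps}

For large $\Lambda$ put $\eta=1/(10\Lambda^2)$. Choose a smooth even function $V>0$ such that
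\[
V(\tau)=\eta+\tau^2\ \text{ for }|\tau|\leq\tfrac12,\qquad V(\tau)=|\tau|\ \text{ for }|\tau|\geq\tfrac32,
\]
and $\ln V$ is increasing and concave on $[\frac12,\infty)$. It is obtained by rounding the corner of $\min\{\ln(\eta+\tau^2),\ln\tau\}$ near $\tau=1$. Then $V$ and $V'$ are bounded on $[-\frac32,\frac32]$ independently of $\Lambda$, and
\begin{equation}\label{V}
VV''-V'^2\leq2\eta,\qquad \int_{-L}^{L}\frac{d\tau}{V}\leq10\Lambda+2\ln L+C\quad\text{for }L\geq2 .
\end{equation}
Suppose $a^2\geq2\max K_h$. On $N\times[-9,9]$ consider the metric
\begin{equation}\label{bridge}
(\Lambda V(\tau))^{-2}\big(d\tau^2+(9a\Lambda)^2h\big).
\end{equation}
Near each end it is the side $r\geq0$ of the $(h,a,\Lambda)$-cusp. By \eqref{conf} and \eqref{V}, it has $K\leq\frac12+\frac15$ everywhere, and $K\leq\frac12-\Lambda^2$ where $|\tau|\geq\frac32$. For large $\Lambda$, its $\tau$-lines have length at most $11$. The region $|\tau|\geq\frac32$ has volume at most $Ca^{n-1}\vol(N,h)/\Lambda$, and the $\tau$-lines in it have length $O(1/\Lambda)$.

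\begin{lem}\label{cyl}
Let $g_0,g_1$ be metrics with $K<1$ on a closed manifold $\Gamma$. Then $\Gamma\times[0,1]$ has a metric with $K<1$ which equals $dr^2+g_i$ near $\Gamma\times\{i\}$, and in which the segments $\{\xi\}\times[0,1]$ have length at most $12$.
\end{lem}

\begin{proof}
Short product cylinders over $g_0$ and $g_1$ are tame. Apply Proposition \ref{collar} to one end of each, with the same $h$, $a$ and $\Lambda$, and join these ends by \eqref{bridge}.
\end{proof}

\subsection{Attaching handles}

\begin{proof}[Proof of Theorem \ref{B}]
The manifold has a handle decomposition with one $0$-handle and no $n$-handles. We give the $0$-handle the metric of a small Euclidean ball. It then suffices to prove the following claim and apply it for $p=1,\dots,n-1$.\medskip

\noindent\textit{Claim:} Let $(W,g)$ be tame, and let $W'$ be obtained from $W$ by attaching disjoint $p$-handles, where $1\leq p\leq n-1$. Then $g$ extends to a tame metric on $W'$ such that $W'\setminus W$ has arbitrarily small volume and lies within distance $12$ of $W$.\medskip

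Put $q=n-p\geq1$. We regard each handle as a ball $W_i\cong D^p\times D^q$ together with a cylinder $S^{p-1}\times D^q\times[-9,9]$. The cylinder joins the attaching region in $\partial W$ to $S^{p-1}\times D^q\subset\partial W_i$. Give each $W_i$ the metric of a small Euclidean ball. Choose a metric $h$ on $N=\partial W\sqcup\bigsqcup_i\partial W_i$ which equals $g_{S^{p-1}}+|dy|^2$ on all these copies of $S^{p-1}\times D^q$.

Apply Proposition \ref{collar} to $W\sqcup\bigsqcup_iW_i$, with $a$ fixed large. Continue the metric by \eqref{bridge}, using $\frac32\leq\tau\leq9$ over $\partial W$, $-9\leq\tau\leq-\frac32$ over each $\partial W_i$, and the whole interval over each $S^{p-1}\times D^q$. Put $Y=9a\Lambda y$. On the cylinders the metric is
\[
(\Lambda V)^{-2}\big(d\tau^2+(9a\Lambda)^2g_{S^{p-1}}+|dY|^2\big).
\]
For small $\sigma>0$, we keep only $\{|\tau|\geq8\}\cup\{|Y|\leq\sigma\}$, with its corners filled in as follows. In the $(|Y|,|\tau|)$-plane, the corner is replaced by the quarter circle of radius $6$ centred at $(\sigma+6,2)$. The two points where this arc meets the straight parts are then slightly smoothed. The result is diffeomorphic to $W'$.

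We check that the boundary is tame. Let $\alpha\in[0,\frac\pi2]$ be the angle between the outward normal and the direction of decreasing $|\tau|$. On the arc we have $|\tau|=2+6\cos\alpha$. By \eqref{princ}, the principal curvature along the arc is
\[
\Lambda\big(-\tfrac16|\tau|+\cos\alpha\big)=-\tfrac13\Lambda .
\]
All other principal curvatures are non-negative, on the arc and on the two straight parts. After smoothing we therefore have $\kappa_-\leq\Lambda/2$, and $\kappa_-=0$ except in $\{|\tau|\geq\frac32\}$. There $K^{\max}+\kappa_-^2\leq\frac12-\frac34\Lambda^2<1$, as required.

The added volume in $\{|\tau|\geq\frac32\}$ is small if $\Lambda$ is large. With $\Lambda$ fixed, the added volume in $\{|\tau|\leq\frac32\}$ tends to zero with $\sigma$. Finally, every new point can be joined to $W$ by following $\tau$-lines and collar segments, crossing one small ball $W_i$ if necessary. This path has length at most $12$.
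\end{proof}

\section{Proof of Theorem \ref{C}: closing up two cusps}\label{sC}

When $n\geq5$, we assume in this section that Theorem \ref{A} holds for $S^{n-2}$. This is used only in Lemma \ref{tube}, and will be supplied by induction in Section \ref{sA}. The argument is organised as follows.
\begin{enumerate}
\item In Section \ref{s:back} we join the two cusps by a metric of large volume on $\Sigma\times S^1$, in which the boundaries of certain balls in $\Sigma$ are totally geodesic.
\item In Section \ref{s:bar} we use barriers on thin annuli to shrink the circle over one ball at a time.
\item In Section \ref{s:C} we prove Theorem \ref{C}, using a proposition that removes the positive curvature created by the shrinking.
\item Sections \ref{s:remove} and \ref{s:tube} contain the proof of that proposition.
\end{enumerate}

\subsection{The background metric}\label{s:back}

Write $\mathbb{T}_P=\R^{n-2}/P\Z^{n-2}$. The following lemma is proved in the appendix.

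\begin{lem}\label{w}
There are finitely many points $x_k\in\mathbb{T}_{10}$, a number $\delta_*\in(0,\frac14)$ and a smooth function $w>0$ on $\mathbb{T}_{10}$ such that the balls of radius $\frac12$ about the $x_k$ cover $\mathbb{T}_{10}$, and
\[
(x-x_k)\cdot\nabla w=w\qquad\text{wherever }\big||x-x_k|^2-1\big|<2\delta_* .
\]
\end{lem}

Take $\Lambda$ large with $P:=2a\Lambda\in10\Z$. Lift $w$ and the points to $\mathbb{T}_P$, and call the lifted points $x_1,\dots,x_J$. In this subsection, constants depend only on $n$. Let $\Sigma=\mathbb{T}_P\times[-2,2]$, with coordinates $(x,y)$, and let $z$ be the coordinate on $S^1=\R/P\Z$. With $A=\Lambda^3$, put
\[
v=\frac{\Lambda w}{A}\,V\Big(\frac{Ay}{w}\Big),\qquad g_\Sigma=v^{-2}(|dx|^2+dy^2),\qquad g_*=g_\Sigma+v^{-2}dz^2 .
\]
Where $|Ay/w|\geq\frac32$ we have $v=\Lambda|y|$, so $g_*$ has curvature $-\Lambda^2$ there. Near $y=\pm2$ it is the side $r\geq0$ of the $(h,a,\Lambda)$-cusp.

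Where $|Ay/w|\leq\frac32$, apply \eqref{conf} to $\bar g=w^{-2}(|dx|^2+dy^2+dz^2)$ and the function $\Lambda A^{-1}V(At)$, with $t=y/w$. Since $|dt|_{\bar g}=1+O(A^{-1})$, we get
\[
K_{g_*}(\Pi)=\Lambda^2\big(VV''|dt|_\Pi^2-V'^2|dt|^2+O(A^{-1})\big),
\]
where $|dt|_\Pi$ is the norm of the restriction of $dt$ to $\Pi$. By \eqref{V}, for large $\Lambda$ we have $K_{g_*}\leq\frac13$ everywhere. The slices $\Sigma\times\{z\}$ are totally geodesic, so $K_{g_\Sigma}\leq\frac13$ as well. Also by \eqref{V}, the $y$-lines of $\Sigma$ have length at most $11$.

Define
\[
\varrho_k=|x-x_k|^2+y^2,\qquad B_k=\{\varrho_k<1\},\qquad Q_k=\{1-\delta_*<\varrho_k<1\}.
\]
The balls $B_k$ cover $\{|y|\leq\frac12\}$. Put $E_kv=(x-x_k)\cdot\nabla_xv+y\,\partial_yv-v$. With $\tau=Ay/w$, differentiation gives
\[
E_kv=\Lambda A^{-1}(V-\tau V')\big((x-x_k)\cdot\nabla w-w\big),
\]
which vanishes for $|\tau|\geq\frac32$. By Lemma \ref{w}, for large $\Lambda$,
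\begin{equation}\label{E}
E_kv=0\ \text{ on }\{|\varrho_k-1|<\delta_*\},\qquad |vE_kv|\leq C\Lambda^{-4}\ \text{ on }B_k .
\end{equation}
Thus $v$ is homogeneous of degree one on $Q_k$. In polar coordinates $(\xi,s)$, with $\xi\in S^{n-2}$ and $s=\frac12\ln\varrho_k$, it follows that
\begin{equation}\label{split}
g_\Sigma=g_\Gamma+F(\xi)^2ds^2\qquad\text{on }Q_k ,
\end{equation}
where $g_\Gamma$ is a metric on $\Gamma=S^{n-2}$ independent of $s$. The level sets of $s$ are totally geodesic, so $K_{g_\Gamma}\leq\frac13$.

Now let $\Phi>0$ be any smooth function on $\Sigma\times S^1$, and consider $g_\Sigma+\Phi^2dz^2$. Its slices are totally geodesic. Every $2$-plane is spanned by $X$ and $\cos\alpha\,X'+\sin\alpha\,\Phi^{-1}\partial_z$, with $X,X'\in T\Sigma$ orthonormal, and has curvature
\begin{equation}\label{warp}
\cos^2\!\alpha\,K_{g_\Sigma}(X,X')-\sin^2\!\alpha\,\Phi^{-1}\nabla^2\Phi(X,X).
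\end{equation}
Here and below $\nabla^2$ is the Hessian of $g_\Sigma$; no $z$-derivative of $\Phi$ appears. We call a positive function $\phi$ on an open subset of $\Sigma$ a \emph{subsolution} if $\nabla^2\phi\geq-\frac12\phi\,g_\Sigma$. By \eqref{warp}, $1/v$ is a subsolution.

Finally, let $\phi=\psi/v$ with $\psi=\Psi(\varrho_k)>0$. Apply \eqref{conf} to the metric $v^{-2}(|dx|^2+dy^2+\psi^2dz^2)$. For a Euclidean unit vector $e$ tangent to $\Sigma$, the plane spanned by $e$ and $\partial_z$ has curvature
\[
vv_{ee}-|\nabla v|^2-\frac v\psi\big(v\psi_{ee}-\nabla v\cdot\nabla\psi\big),
\]
where the derivatives are Euclidean. The first two terms together are a sectional curvature of $g_*$. Hence
\begin{equation}\label{hess}
-\phi^{-1}\nabla^2\phi\leq\Big(\frac13+\frac{2\Psi'}{\Psi}\,vE_kv\Big)g_\Sigma-\frac{\Psi''}{\Psi}\,d\varrho_k\otimes d\varrho_k .
\end{equation}

\subsection{Barriers on thin annuli}\label{s:bar}

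From now on $\Lambda$ is fixed, and integrals over $\Sigma$ are taken with respect to $g_\Sigma$.

\begin{prop}\label{phi}
For every $\ep'>0$, there are smooth positive functions $\phi_0,\dots,\phi_J$ on $\Sigma$ with the following properties.
\begin{enumerate}[(a)]
\item $\phi_0$ is a subsolution on $\Sigma$, and equals $1/v$ near $\partial\Sigma$.
\item $\phi_j-\phi_{j-1}$ has compact support in $B_j\setminus\bigcup_{k>j}\overline{B_k}$.
\item On $B_j$, the function $\phi_{j-1}$ is a subsolution, and
\[
\nabla^2\phi_j\geq-\tfrac12\phi_j\,g_\Sigma-\lambda_j\,d\varrho_j\otimes d\varrho_j
\]
for a smooth function $\lambda_j\geq0$ with compact support in $Q_j\setminus\bigcup_{k>j}\overline{B_k}$.
\item $\int_\Sigma\phi_J\leq\int_{\{|y|\geq1/2\}}v^{-1}+\ep'$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1:} We define the barriers. For $b_k\geq1$ and $0<\delta_k<\delta_*/2$, let
\[
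\ell_k=\frac{b_k}{v}\cdot\frac{1+\delta_k-\varrho_k}{\delta_k}\quad\text{on }\{\varrho_k\leq1+\delta_k\},
\]
and let $\ell_k=0$ elsewhere. Across the annulus $\{1<\varrho_k<1+\delta_k\}$, the function $\ln(v\ell_k)$ falls from $\ln b_k$ to $-\infty$. On $\overline{B_k}$ we have $\ell_k\geq b_k/v$. By \eqref{E} and \eqref{hess}, $\ell_k$ is a subsolution wherever it is positive, provided $C\Lambda^{-4}/\delta_*\leq\frac1{12}$. This condition does not involve $b_k$ or $\delta_k$, and we may assume it.

On $B_k$ let $r_k=\Psi_k(\varrho_k)/v$. Here $\Psi_k$ is any smooth function with $0<\Psi_k\leq2b_k$, such that $r_k=\ell_k$ near $\partial B_k$ and $\Psi_k=\delta_k$ on $[0,1-\delta_k]$. By \eqref{E} and \eqref{hess}, $r_k$ is a subsolution on $\{\varrho_k\leq1-\delta_k\}$. On the rest of $B_k$ it satisfies the subsolution inequality up to a multiple of $d\varrho_k\otimes d\varrho_k$.\medskip

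\noindent\textbf{Step 2:} We combine the barriers by a regularised maximum. Fix a smooth convex function $m$ with $m(t)=1$ for $t\leq\frac12$ and $m(t)=t$ for $t\geq2$. For $f>0$ and $\ell\geq0$, put $f\vee\ell=f\,m(\ell/f)$. This expression is convex and homogeneous of degree one in $(f,\ell)$, and its partial derivatives $\beta_1,\beta_2$ lie in $[0,1]$. Therefore $f\vee\ell\leq f+\ell$, and
\begin{equation}\label{max}
\nabla^2(f\vee\ell)\geq\beta_1\nabla^2f+\beta_2\nabla^2\ell,\qquad f\vee\ell=\beta_1f+\beta_2\ell .
\end{equation}
For a smooth positive function $f$ on $\Sigma$, define
\[
L_kf=f\vee\ell_k,\qquad R_kf=\begin{cases}f\vee\ell_k&\text{on }\Sigma\setminus B_k,\\ r_k&\text{on }B_k.\end{cases}
\]
The function $L_kf$ is smooth, since it equals $f$ near $\{\ell_k=0\}$. By \eqref{max}, $L_k$ preserves subsolutions. It also preserves the inequality in (c), for a given $\lambda_j$.

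We choose the constants in the order $b_1,\delta_1,b_2,\delta_2,\dots$. Let $\mathcal F_{k-1}$ be the finite set of functions obtained from $1/v$ by applying either $L_i$ or $R_i$ for $i=1,\dots,k-1$ in turn. Choose $b_k$ so that $b_k/v\geq3f$ on $\Sigma$ for all $f\in\mathcal F_{k-1}$. Whatever $\delta_k$ is, we then have
\begin{equation}\label{hide}
L_kf=\ell_k\quad\text{near }\overline{B_k},\qquad\text{for all }f\in\mathcal F_{k-1}.
\end{equation}
In particular, $R_kf$ is smooth, and it differs from $L_kf$ only on a compact subset of $B_k$. Then choose $\delta_k$ so small that
\begin{equation}\label{small}
\int_{\Sigma\setminus B_k}\ell_k+\int_{B_k}r_k<\frac{\ep'}{J}.
\end{equation}
This is possible because $v\ell_k$ and $vr_k$ are at most $2b_k$ on their respective parts of the shell $\{|\varrho_k-1|\leq\delta_k\}$, while the integrands are at most $\delta_k/v$ off this shell.\medskip

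\noindent\textbf{Step 3:} Define
\[
\phi_j=L_J\cdots L_{j+1}R_j\cdots R_1(1/v).
\]
Property (a) is immediate. The functions $\phi_j$ and $\phi_{j-1}$ differ only in the use of $R_j$ in place of $L_j$, so they agree outside a compact subset of $B_j$. For $k>j$, \eqref{hide} shows that both equal $L_J\cdots L_{k+1}\ell_k$ near $\overline{B_k}$. This proves (b).

On $B_j$ we have $\phi_{j-1}=L_J\cdots L_{j+1}\ell_j$ and $\phi_j=L_J\cdots L_{j+1}r_j$. So $\phi_{j-1}$ is a subsolution there, and $\phi_j$ is one up to a multiple of $d\varrho_j\otimes d\varrho_j$. The error term is needed only on
\[
\{\varrho_j\geq1-\delta_j\}\cap\supp(\phi_j-\phi_{j-1}),
\]
which is a compact subset of $Q_j\setminus\bigcup_{k>j}\overline{B_k}$. This proves (c).

Finally, $R_kf\leq f+\ell_k$ outside $B_k$ and $R_kf=r_k$ inside. Iterating and using \eqref{small} gives
\[
\int_\Sigma\phi_J\leq\int_{\Sigma\setminus\bigcup_kB_k}v^{-1}+\ep' ,
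\]
which implies (d).
\end{proof}

\subsection{Proof of Theorem \ref{C}}\label{s:C}

By \eqref{warp} and property (c), replacing $\phi_{j-1}$ with $\phi_j$ creates excess curvature in a single $2$-plane at each point. The next proposition removes curvature of this kind.

\begin{prop}\label{remove}
Let $g_\Gamma$ be a metric with $K<1$ on $\Gamma=S^{n-2}$, and let $O$ be a bounded open rectangle in the $(s,z)$-plane. On $\Gamma\times O$, let
\[
g=g_\Gamma+F^2ds^2+\Phi^2dz^2,\qquad\omega=F\Phi\,ds\wedge dz,
\]
where $F$ and $\Phi$ are smooth positive functions. Suppose that
\begin{equation}\label{excess}
K_g(\Pi)<1+\mu\,\omega(\Pi)^2\qquad\text{for all $2$-planes }\Pi,
\end{equation}
where $0\leq\mu\in C_c^\infty(\Gamma\times O)$ and $\omega(\Pi)$ is the value of $\omega$ on an orthonormal basis of $\Pi$. Let $\ep''>0$. Then there are a metric $g'$ on $\Gamma\times O$ with $K_{g'}<1$, a finite union $Z$ of closed intervals with $|Z|<\ep''$, and finitely many disjoint compact tubes in $\{z\in Z\}$, such that:
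\begin{enumerate}[(i)]
\item $g'=g$ outside a compact subset of $\supp\mu\cup\{z\in Z\}$, and the volume of this subset increases by less than $\ep''$;
\item $g'\leq2g$ outside the tubes, and every point of a tube is within $g'$-distance $D_1(n)+1$ of its boundary, where $D_1(n)$ is the constant of Lemma \ref{tube};
\item any curve in a tube with endpoints on its boundary can be replaced by a curve in that boundary which is at most twice as long with respect to $g$.
\end{enumerate}
\end{prop}

We postpone its proof to Section \ref{s:remove}, and first finish the proof of the theorem.

\begin{proof}[Proof of Theorem \ref{C}]
The $g_*$-volume of $\{|y|\geq\frac12\}$ is
\[
P\int_{\{|y|\geq1/2\}}v^{-1}\leq CP^{n-1}\Lambda^{-n}\leq Ca^{n-1}/\Lambda .
\]
Take $\Lambda$ so large that this is less than $\ep/4$. Apply Proposition \ref{phi} with $\ep'=\ep/(4P)$, so that $P\int_\Sigma\phi_J<\ep/2$.

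Let $\ep''>0$. For $j=0,\dots,J$ we construct a metric $g_j$ on $\Sigma\times S^1$ with $K<1$, a function $\Phi_j$ on $\Sigma\times S^1$, and a finite union $I_j\subset S^1$ of open intervals, such that:
\begin{enumerate}
\item $|S^1\setminus I_j|\leq2j\ep''$;
\item each $\Phi_j(\cdot,z)$ is a convex combination of $\phi_0,\dots,\phi_j$, and equals $\phi_j$ if $z\in I_j$;
\item $g_j=g_\Sigma+\phi_j^2dz^2$ on $B_k\times I_j$ for all $k>j$;
\item $\vol(g_j)\leq\vol(g_\Sigma+\Phi_j^2dz^2)+j\ep''$.
\end{enumerate}
We start with $\Phi_0=\phi_0$ and $g_0=g_\Sigma+\phi_0^2dz^2$, and let $I_0$ be $S^1$ minus a point. Then $K_{g_0}<1$ by (a) and \eqref{warp}.

Suppose that step $j-1$ is complete. Choose $\zeta\in C_c^\infty(I_{j-1})$ with $0\leq\zeta\leq1$, equal to $1$ on a finite union $I'$ of open intervals with $|I_{j-1}\setminus I'|<\ep''$. Put
\[
\Phi_j=\Phi_{j-1}+\zeta(z)(\phi_j-\phi_{j-1}).
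\]
On $B_j\times I_{j-1}$, replace $g_{j-1}=g_\Sigma+\phi_{j-1}^2dz^2$ with $g_\Sigma+\Phi_j^2dz^2$. By (b), the result is smooth. On this region $\Phi_j=(1-\zeta)\phi_{j-1}+\zeta\phi_j$, so (c) gives
\[
\nabla^2\Phi_j\geq-\tfrac12\Phi_j\,g_\Sigma-\zeta\lambda_j\,d\varrho_j\otimes d\varrho_j .
\]
By \eqref{warp}, the new metric has $K<1$ outside $Q_j\times I_{j-1}$. By \eqref{split} and \eqref{warp}, on each component of $Q_j\times I_{j-1}$ it satisfies the hypotheses of Proposition \ref{remove}, with
\[
\mu=\zeta\lambda_j|d\varrho_j|^2_{g_\Sigma}/\Phi_j .
\]
Apply the proposition on each component, dividing $\ep''$ among them. Call the result $g_j$, and let $I_j$ be $I'$ with the sets $Z$ removed. Properties 1, 2 and 4 are clear. For property 3, let $k>j$. Then $\phi_j=\phi_{j-1}$ on $B_k$, and $\supp\mu$ does not meet $B_k\times S^1$, so nothing has changed on $B_k\times I_j$. This completes the induction.

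The metric $g_J$ agrees with $g_*$ near the boundary, and
\[
\vol(g_J)\leq P\int_\Sigma\phi_J+2J\ep''\max_j\int_\Sigma\phi_j+J\ep'' .
\]
The functions $\phi_j$ were fixed before $\ep''$, so this is less than $\ep$ when $\ep''$ is small.

It remains to estimate distances. The set on which Proposition \ref{remove} alters the metric at step $j$ is disjoint from $B_k\times I_j$ for $k>j$, so it is never altered again. Hence all the tubes are disjoint, and (ii) and (iii) hold for $g_J$ relative to $g_\Sigma+\Phi_J^2dz^2$. A point outside the tubes lies on a $y$-line joining the two boundary components, of $g_\Sigma$-length at most $11$. Diverting this line around the tubes gives a curve of $g_J$-length at most $22\sqrt2<32$. So we may take $D'(n)=D_1(n)+33$.
\end{proof}

\subsection{Proof of Proposition \ref{remove}}\label{s:remove}

We push the excess curvature into the cone points of thin product tubes, and then refill the tubes by means of the following lemma, which is proved in Section \ref{s:tube}.

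\begin{lem}\label{tube}
Let $g_\Gamma$ be a metric with $K<1$ on $\Gamma=S^{n-2}$, and let $\ep>0$. For all sufficiently small $\delta$, there is a metric on $\Gamma\times D^2$ with $K<1$ and volume less than $\ep$, which equals $g_\Gamma+dr^2+\delta^2d\theta^2$ near the boundary. Every point is within a distance $D_1(n)$ of the boundary.
\end{lem}

\begin{proof}[Proof of Proposition \ref{remove}]
Write $\gamma=F^2ds^2+\Phi^2dz^2$. We work over a fixed compact neighbourhood in $O$ of the projection of $\supp\mu$, on which \eqref{excess} holds with a uniform margin.

Each fibre $\Gamma_o=\Gamma\times\{o\}$ is totally geodesic, and its normal frame $F^{-1}\partial_s,\Phi^{-1}\partial_z$ is parallel. Let $(\xi,Y)\in\Gamma\times\R^2$ be the corresponding Fermi coordinates. Then $g$ agrees to first order along $\Gamma_o$ with
\[
g^o=g_\Gamma+|dY|^2,
\]
and $K_{g^o}<1$. There are constants $c_1,c_2$, depending only on $g$, such that for all small $\rho$,
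\[
\{|(s,z)-o|\leq\rho\}\subset\{|Y|\leq c_1\rho\},\qquad\{|Y|\leq2c_1\rho\}\subset\{|(s,z)-o|\leq c_2\rho\}.
\]
We choose in turn a small $\vartheta>0$, a small $\beta>0$, and finally a small scale $t>0$. Constants in terms written $O(t^j)$ may depend on everything chosen before $t$.\medskip

\noindent\textbf{Step 1:} We choose three model functions.

First take a smooth $\Z^2$-periodic function $f$ on $\R^2$ which vanishes near the lattice points and has no critical points outside the open $\vartheta$-discs about them. To obtain it, move the critical points of a Morse function on $T^2$ into one disc by a diffeomorphism, and alter the function inside that disc. For large constants $C$ and $C'$, the function $U=C'(e^{Cf}-1)$ satisfies
\[
\mathcal LU:=F^{-2}U_{11}+\Phi^{-2}U_{22}\geq1
\]
outside the $\vartheta$-discs, for all values that $F$ and $\Phi$ take on $\supp\mu$. Choose a constant $\mu_1$ with $\mu\,\mathcal LU+\mu_1\geq\mu$ everywhere. Choose $\rho_0\in(0,c_1\vartheta)$ so that, for small $t$, the function $U(s/t,z/t)$ vanishes on $\{|Y|\leq\rho_0t\}$ about each fibre over $t\Z^2$.

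Next take a radial cut-off $\chi:\R^2\to[0,1]$, supported in $\{|Y|\leq\rho_0\}$ and equal to $1$ on some disc $\{|Y|\leq\rho_1\}$, with
\[
|Y||\nabla\chi|+|Y|^2|\nabla^2\chi|\leq\beta .
\]
A slowly varying function of $\ln|Y|$ has these properties.

Finally take a radial function $G$ on $\R^2\setminus\{0\}$ which vanishes for $|Y|\geq2c_1\vartheta$ and satisfies
\[
\Delta G\geq0,\qquad\Delta G\geq\mu_1\ \text{ for }\tfrac12\rho_1\leq|Y|\leq c_1\vartheta,\qquad\Delta G=0\ \text{ near }0 .
\]
It is found by prescribing $\Delta G$ and integrating inwards. Near the origin, $G=-c\ln|Y|+c'$ with $c>0$.\medskip

\noindent\textbf{Step 2:} We perturb the metric. Let $o$ range over the points of $t\Z^2$ within distance $t$ of the projection of $\supp\mu$. Put
\[
u=t^2\mu\,U(s/t,z/t),\qquad u_o=t^2G(Y/t),
\]
and define, away from the fibres $\Gamma_o$,
\[
\tilde g=g+2u\gamma+\sum_o\Big(\chi(Y/t)(g^o-g)+(e^{2u_o}-1)|dY|^2\Big).
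\]
If $c_2\vartheta<\frac14$, the terms of the sum have disjoint supports. Let $Z$ be the union of the intervals of radius $c_2\vartheta t$ about the $z$-coordinates of the points $o$. Then $\tilde g=g$ outside $\supp\mu\cup\{z\in Z\}$. Moreover $|Z|\leq C\vartheta$ with $C$ depending only on $g$ and $O$, and we fix $\vartheta$ so that $|Z|<\ep''$. The tubes in the statement are the sets $\{|Y|\leq\rho_1t/2\}$.

On $\{0<|Y|\leq\rho_1t\}$ we have
\begin{equation}\label{prod}
\tilde g=g_\Gamma+e^{2u_o}|dY|^2 .
\end{equation}
The second factor is non-positively curved because $\Delta G\geq0$. Hence $K_{\tilde g}<1$ there.

Outside the tubes, $\tilde g-g$ is $O(t^2)$, its first derivatives are $O(t)$, and its second derivatives are $O(1)$. Up to $O(t)$, the change in the curvature tensor is therefore linear in these second derivatives, and we can compute the contribution of each term separately.
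\begin{itemize}
\item The only second derivatives of $u$ which are not $O(t)$ are those of $U$ in the $(s,z)$-directions. As for a conformal change of the surface factor in a product, the term $2u\gamma$ contributes $-\mu(\mathcal LU)\,\omega(\Pi)^2+O(t)$.
\item Likewise the term containing $u_o$ contributes $-(\Delta G)\,\omega(\Pi)^2+O(t)$.
\item The tensor $g^o-g$ vanishes to second order along $\Gamma_o$. So the term containing $\chi$ contributes $\chi\cdot(K_{g^o}-K_g)(\Pi)$, with an error at most $C\beta+O(t)$. Here $C$ depends only on $g$.
\end{itemize}
By Step 1, $\mu\,\mathcal LU+\Delta G\geq\mu$ outside the tubes. Consequently
\[
K_{\tilde g}(\Pi)\leq(1-\chi)\big(K_g(\Pi)-\mu\,\omega(\Pi)^2\big)+\chi K_{g^o}(\Pi)+C\beta+O(t).
\]
By \eqref{excess}, this is less than $1$ if $\beta$, and then $t$, are small enough.

For small $t$ we also have $\tilde g\leq2g$ outside the tubes, and the volume increases by less than $\ep''/2$. Property (iii) holds because $g=(1+O(t^2))g^o$ on a tube, and an arc of a circle is at most $\pi/2$ times as long as its chord.\medskip

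\noindent\textbf{Step 3:} We remove the singularities. Near $Y=0$, the second factor in \eqref{prod} is a flat cone $dr^2+\alpha^2r^2d\theta^2$, with $\alpha=1-ct^2>0$. For small $\delta$, replace $\alpha r$ by a convex function which equals $\delta$ near $r=0$ and $\alpha r$ for $r\geq2\delta/\alpha$. The surface remains non-positively curved, and the metric now has a product boundary $\Gamma\times S^1_\delta$. Attach to it the copy of $\Gamma\times D^2$ given by Lemma \ref{tube}. This restores the original smooth manifold, by a diffeomorphism which is the identity outside the tubes. As the number of tubes is already fixed, the total volume added in this step can be made less than $\ep''/2$. Properties (i) and (ii) follow.
\end{proof}

\subsection{Proof of Lemma \ref{tube}}\label{s:tube}

For small $\delta$, let $D_\delta$ be the disc with metric $dr^2+b(r)^2d\theta^2$, defined as follows. The function $b$ equals $2\sin(r/2)$ until it has passed its maximum and fallen to $3\delta$. It then turns convex and levels off at the value $\delta$, with $b''\geq-b/4$ throughout. Thus $D_\delta$ has $K\leq\frac14$, area at most $17\pi$, radius at most $7$, and a product boundary $S^1_\delta$.\medskip

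\noindent\textbf{Case 1: $n\neq4$.} There is a metric $g_1$ on $\Gamma$ with $K<1$ and volume less than $\ep/(34\pi)$. This is trivial for $n=3$, and is our standing assumption for $n\geq5$. Let $\mathcal Y$ be the cylinder from $g_\Gamma$ to $g_1$ given by Lemma \ref{cyl}, and form
\[
(\mathcal Y\times S^1_\delta)\cup\big((\Gamma,g_1)\times D_\delta\big).
\]
This is $\Gamma\times D^2$, with $K<1$. Its volume is at most $2\pi\delta\vol(\mathcal Y)+\ep/2$, and every point is within distance $19$ of the boundary.\medskip

\noindent\textbf{Case 2: $n=4$.} As in Case 1, Lemma \ref{cyl} reduces the problem to a single metric $g_\Gamma$ of our choice. We use the following theorem of Ivan\v{s}i\'c \cite{Iv04,Iv12}: \textit{the standard smooth $S^4$ is the union of five disjoint copies of $T^2\times D^2$ and a compact manifold $X$ obtained by truncating the cusps of a complete hyperbolic four-manifold of finite volume.}

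In each cusp of $X$, replace the warping function $e^{-r}$ by a convex function which becomes constant. This gives a metric on $X$ with $K\leq0$ and flat product ends. We scale it by $\delta^2$. Every diffeomorphism of $T^3$ is isotopic to an affine one \cite{Wal68}, so we may take the gluing maps to be affine. To each end attach a collar $dr^2+\delta^2h_r$, where $h_r$ is a path of translation-invariant metrics from the cusp metric to $g_{T^2}+d\theta^2$, constant near its endpoints. The curvature of this collar does not depend on $\delta$, and is less than $1$ if the path is traversed slowly. Now fill each end with $(T^2,\delta^2g_{T^2})\times D_\delta$. The result is a metric on $S^4$ with $K<1$, bounded diameter and volume $O(\delta^2)$.

Next we create the boundary. Let $\mathcal Y_0$ be $T^2\times[0,1]$ with an open ball removed. Fix a metric on $\mathcal Y_0$ with $K<1$, which is a product near the boundary and induces $c^2g_{T^2}$ on both tori. Such a metric exists for large $c$, by scaling. Let $g_\Gamma$ be the metric induced on the boundary sphere. Extend each torus end by $dr^2+b(r)^2g_{T^2}$, where $b$ decreases from $c$ to $\delta$ over an interval of length at most $5$, is constant near the endpoints, and satisfies $b''\geq-b/4$. The resulting manifold $\mathcal Y_\delta$ has $K<1$, and its volume and diameter are bounded independently of $\delta$.

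Insert $\mathcal Y_\delta\times S^1_\delta$ between one of the five fillings and its collar. We obtain $S^4$ minus a copy of $D^3\times S^1$, which is swept out by rotating a small ball about a two-dimensional disc in a chart. By the standard decomposition $S^4=(D^3\times S^1)\cup(S^2\times D^2)$, this manifold is $S^2\times D^2$, with the required product structure on its boundary. It has $K<1$, bounded diameter and volume $O(\delta)$. \qed

\section{Proof of Theorem \ref{A}: closed manifolds}\label{sA}

We argue by induction on $n\geq3$. The assumption made in Section \ref{sC} is empty for $n=3,4$, and follows from the induction hypothesis for $n\geq5$. So Theorem \ref{C} is available in dimension $n$.

Embed $T^{n-1}\times[-1,1]$ in a coordinate ball of $M$. The closure of its complement consists of two compact connected manifolds $W_1$ and $W_2$, each bounded by a torus. By Theorem \ref{B}, they have tame metrics of diameter at most $24n$ and total volume less than $\ep/3$. We may assume $\ep<1$.

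Apply Proposition \ref{collar} to $W_1\sqcup W_2$, with $\ep/3$ in place of $\ep$ and with $h$ the standard metric on each boundary torus. Fix $a\geq a_0$. For all large $\Lambda$, the extended pieces end in $(h,a,\Lambda)$-cusps. Choose such a $\Lambda$ for which Theorem \ref{C} also provides a metric on $T^{n-1}\times[-1,1]$ of volume less than $\ep/3$.

The three pieces fit together smoothly and give a metric on $M$ with $K<1$ and volume less than $\ep$. Its diameter is at most $48n+2D'(n)+2$. \qed

\appendix
\section{Proof of Lemma \ref{w}: a function homogeneous near several spheres}

Choose finitely many points $x_k$ whose open balls of radius $\frac12$ cover $\mathbb{T}_{10}$, and let $S_k$ be the unit sphere about $x_k$. By Sard's theorem, after a small perturbation of the centres we may assume the following: at every point $x$, the vectors $X_k=x-x_k$ with $x\in S_k$ are linearly independent. Each non-empty intersection $S_I=\bigcap_{k\in I}S_k$ is then a closed submanifold of codimension $|I|$. We seek $u=\ln w$ with $X_ku=1$ near $S_k$ for every $k$.

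Near a point of $S_I$, lift the centres $x_k$, $k\in I$, to $\R^{n-2}$, and let $\mathcal A$ be their affine hull. The fields $X_k$, $k\in I$, span the tangent spaces of the affine $|I|$-planes containing $\mathcal A$. These planes foliate a neighbourhood of the point and meet $S_I$ orthogonally. The system
\[
X_ku=1,\qquad k\in I,
\]
has the solution $\ln\operatorname{dist}(\cdot,\mathcal A)$, and any two solutions differ by a function which is locally constant on the leaves. Hence every smooth function on $S_I$ extends to a unique germ of a solution along $S_I$.

We now use descending induction on $|I|$. Suppose that $u$ has been defined near all the $S_{I'}$ with $|I'|>j$, and solves the corresponding systems. For each $I$ with $|I|=j$, choose a smooth function on $S_I$ which agrees with $u$ near these deeper intersections, and extend it to a solution near $S_I$. By uniqueness, this extension agrees with $u$ near the deeper intersections in $S_I$. Two different sets $S_I$ with $|I|=j$ meet only in deeper intersections. So, after shrinking the neighbourhoods, the extensions fit together.

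When $j=1$ we have a function $u$ near $\bigcup_kS_k$. Shrink its domain once more, extend it smoothly to $\mathbb{T}_{10}$, and put $w=e^u$. By compactness, the required identity holds for some $\delta_*>0$. \qed

\end{document}
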